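# Soliton resolution for perturbations of the focusing nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper proves soliton resolution (Theorem 1.6 below) for the perturbed focusing NLS equation

$$iu_t+u_{xx}+2|u|^2u-\varepsilon g(|u|^2)u=0,\qquad u(0)=u_0\in\mathcal S(\mathbb R).\tag{1.1}$$

Here $g$ is smooth and real, $g(0)=g'(0)=0$, and $\varepsilon>0$ is small. The basic example is the cubic–quintic equation, $g(s)=s^2$. The data are generic and of any size: neither the number of solitons nor the amplitude of the radiation is restricted.

Deift and Zhou [DZ2] developed the corresponding perturbation theory in the defocusing case, where there are no solitons. Their a priori estimates [DZ3] for Riemann–Hilbert problems (RHP's) were proved for that purpose; see also [CLT]. The focusing case is Problem 12 in Deift's list [D], which asks for the long-time behavior already near a $k$-soliton, $k\ge2$.

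We first fix some definitions. For $\varepsilon=0$, (1.1) is the compatibility condition for

$$\psi_x=\begin{pmatrix}-iz&u\\-\bar u&iz\end{pmatrix}\psi,\qquad 
\psi_t=\begin{pmatrix}-2iz^2+i|u|^2&2zu+iu_x\\-2z\bar u+i\bar u_x&2iz^2-i|u|^2\end{pmatrix}\psi .\tag{1.2}$$

Let $1/a(z)$ be the transmission coefficient of $u_0$.

**Definition 1.3.** The function $u_0$ is *generic* if $a$ has no real zeros, and its zeros $z_1,\dots,z_N\in\mathbb C_+$, $N\ge0$, are simple and have distinct real parts.

Such data form an open dense set (see [BC], [BJM]). We write $-2iz_j=\lambda_j^0=\eta_j^0+i\xi_j^0$, with $\xi_1^0<\dots<\xi_N^0$.

Let $Q_{\varepsilon,\eta}$ be the even decaying solution of $Q''-\eta^2Q+2Q^3-\varepsilon g(Q^2)Q=0$ near $\eta\operatorname{sech}\eta x$. For $p_j=(\lambda_j,x_j,\theta_j)$, $\lambda_j=\eta_j+i\xi_j$, set

$$Q_\varepsilon(p_j)=e^{i\theta_j+i\xi_j(x-x_j)}Q_{\varepsilon,\eta_j}(x-x_j),\qquad \omega(p_j)=(0,\,2\xi_j,\,\eta_j^2+\xi_j^2).\tag{1.4}$$

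Then $Q_\varepsilon(p_j(t))$ solves (1.1) when $\dot p_j=\omega(p_j)$. With $G(s)=\int_0^sg$, define

$$k(\eta)=\int_{\mathbb R}\Big(sg'(s)-3g(s)+\frac{4G(s)}s\Big)\Big|_{s=\eta^2\operatorname{sech}^2\eta x}\,dx .\tag{1.5}$$

For $g(s)=s^m$, $m=2,3,\dots$, the integrand is $\frac{(m-1)^2}{m+1}s^m$, so $k>0$.

**Theorem 1.6.** *Let $u_0$ be generic, suppose that $k_j:=k(\eta_j^0)>0$ for all $j$, and let $0<\beta<1/8$. There are $\varepsilon_0,T_0,C>0$ such that for $0<\varepsilon<\varepsilon_0$ the solution of (1.1) is global and, for $t\ge T_0$,*

$$u(t)=\sum_{j=1}^NQ_\varepsilon(p_j(t))+\varrho(t),\qquad \|\varrho(t)\|_\infty\le Ct^{-1/2}.\tag{1.7}$$

*There is a bounded continuous $W\in L^2(\mathbb R)$ such that*

$$\varrho(t,x)=t^{-1/2}W(x/t)\exp\Big(\frac{ix^2}{4t}+2i|W(x/t)|^2\log t\Big)+\mathcal E(t,x),\tag{1.8}$$

*where $\|\mathcal E\|_\infty\le C_\varepsilon t^{-3/4+\beta}$ and $\|\mathcal E\|_2\to0$. There are solutions $p_j^+(t)$ of $\dot p_j^+=\omega(p_j^+)$ such that*

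$$|p_j(t)-p_j^+(t)|\le C_\varepsilon t^{-1/2+2\beta},\qquad |\lambda_j^+-\lambda_j^0|\le C\varepsilon\log\tfrac1\varepsilon,\qquad W(2\xi_j^+)=0.\tag{1.9}$$

**Remark 1.10.** (a) The theorem covers all generic data for $iu_t+u_{xx}+2|u|^2u-\varepsilon|u|^lu=0$, $l=4,6,\dots$.

(b) The limiting radiation vanishes at every soliton velocity, which is in general false for $\varepsilon=0$. So the perturbation changes the profile by an amount of order one. This happens at times of order $\varepsilon^{-2}$.

(c) If $k_j<0$, the solitary wave has an internal mode (cf. [PKA]). We do not treat $k_j\le0$, nor solitons with equal velocities.

For $\varepsilon=0$, soliton resolution is proved in [BJM]. The earlier results for $\varepsilon>0$ known to us concern small perturbations of solitary waves. Martel [M] and Rialland [R] prove local asymptotic stability of one wave, and the integrand of (1.5) occurs in [R]. Collot and Germain [CG] prove full asymptotic stability of one wave when there is no internal mode or resonance. Li [L] treats the resonant cubic case without inverse scattering. Perelman [P] considers weakly interacting solitons for nonlinearities that vanish to high order at zero.

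Our proof removes the solitons by a Bäcklund transformation, a device used for the integrable equation in [MP], [KT]. In the perturbed equation each soliton leaves behind a weak repulsive potential, essentially $\varepsilon k_j\delta(x-x_j)$. This potential is negligible for $t\ll\varepsilon^{-2}$ and acts as a wall for $t\gg\varepsilon^{-2}$. In between there is no small parameter. The limiting problem in that range, however, is a second integrable system, NLS on a half-line with a Robin condition. We control it by a priori RHP estimates in the manner of [DZ3].

To state the reduction, let $\mathcal D$ be the set of $(w,p)$, $w\in C_b(\mathbb R)$, $p=(p_1,\dots,p_N)$, with $\|w\|_\infty<c$, $|\lambda_j-\lambda_j^0|<c$ and $x_{j+1}-x_j>1/c$, where $c$ is small. Put $J=x+2it\partial_x$ and

$$\begin{gathered}w=t^{-1/2}e^{ix^2/4t}v(t,x/t),\qquad X=\|Jw\|_2=2\|v_y\|_2,\\ E^2=X^2+4\varepsilon t^2\sum_j k_j|w(t,x_j)|^2 .\end{gathered}\tag{1.11}$$

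Our bootstrap hypothesis, with constants $M$ and $L$, is

$$\|v\|_\infty\le M,\qquad E\le Lt^{1/4},\qquad |\lambda_j-\lambda_j^0|\le\varepsilon^{1/2},\qquad |x_j-2\xi_jt|\le\log^2t.\tag{1.12}$$

Let $H^s_{\pm,j}$ have the norm $\|\cosh(\nu_0(x-x_j))^{\pm1}f\|_{H^s}$, with $\nu_0>0$ small and fixed, and let $n=\sum_j\|w\|_{H^1_{-,j}}$. Since $|\partial_x|w||\le|Jw|/2t$, (1.12) gives

$$n\le C\Big(\sum_j|w(t,x_j)|+X/t\Big),\qquad n^2=O(t^{-1}),\qquad \varepsilon n^2=O(t^{-3/2}).\tag{1.13}$$

**Remark on Notation 1.14.** We write $\langle f,h\rangle=\int f\bar h$. Constants $C,c$ are independent of $\varepsilon$, of time *and of $L$*. Constants in $O(\cdot)$ may depend on $L$. The symbol $o(1)$ refers to $\varepsilon\to0$ and time tending to infinity, with all other parameters fixed. A norm $\|\cdot\|$ without subscript is the $L^2$ norm.

**Reduction Lemma 1.15.** *For small $\varepsilon\ge0$ there is a local diffeomorphism $\mathcal U_\varepsilon:\mathcal D\to C_b(\mathbb R)$, within $O(\varepsilon)$ of the $N$-fold Bäcklund transformation, with the following property. Suppose the solution of (1.1) is $u=\mathcal U_\varepsilon(w,p)$, that (1.12) holds, and that $t$ is large. Then*

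$$iw_t+w_{xx}+2|w|^2w=F_0+\sum_{j=1}^N(\varepsilon K_jw+F_j).\tag{1.16}$$

*The operator $K_j=K_j(\lambda,x_j)$ is complex linear and depends on $x_j$ by translation. It and its first derivatives in $(\lambda,x_j)$ map $H^1_{-,j}$ to $H^1_{+,j}$ with norm at most $C$. Moreover*

$$\langle K_je^{i\xi_jx},e^{i\xi_jx}\rangle=k(\eta_j)+O(\varepsilon),\tag{1.17}$$

$$\|F_j\|_{H^1_{+,j}}=O(t^{-3/2}),\qquad \|F_0\|_\infty=O(t^{-2}),\qquad \|JF_0\|=O(t^{-1}),\tag{1.18}$$

$$|\dot p_j-\omega(p_j)|\le C(n^2+e^{-ct}),\qquad |\dot\lambda_j|\le C\varepsilon(n^2+e^{-ct}).\tag{1.19}$$

Section 2 proves this lemma, and Section 3 contains the a priori estimates. Theorem 1.6 is proved in Section 4, apart from one proposition about a model problem, which is proved in Section 5.

## 2. Proof of the Reduction Lemma

There are six steps.

**Step 1 (local maps).** For $\nu>0$ put

$$h^\sharp=|h|+e^{-\nu|\cdot|}*|h|,\qquad h^\flat(x)=\sup_se^{-\nu|x-s|}|h(s)|,\qquad e_j=e^{-\nu|x-x_j|}.$$

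Let $\Psi:\mathcal D\to C_b$ be smooth and commute with translations and phase rotations. We call $\Psi$ *local* if each derivative satisfies, for some $C,\nu$ independent of $\varepsilon$,

$$|\partial_p^aD_w^l\Psi[h_1,\dots,h_l]|\le C\,h_1^\sharp h_2^\flat\cdots h_l^\flat\qquad(l\ge0),\tag{2.1}$$

with an extra factor $e_j$ whenever $\partial_p^a$ involves $x_j$ or $\theta_j$. We call $\Psi$ *localized* if these bounds hold with a further factor $\sum e_j$. For a scalar attached to the $j$th soliton, we require the same bounds evaluated at $x=x_j$.

The bounds (2.1) survive products, composition with smooth functions, integration against exponentially decaying kernels, and Neumann series with a small parameter, at the cost of decreasing $\nu$. Hence they pass to solutions of contraction equations. Only finitely many derivatives enter our estimates, and we take $\nu_0$ much smaller than all the exponents $\nu$ that occur.

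Differentiating the symmetries gives, for any $\xi\in\mathbb R$,

$$(\partial_x-i\xi)\Psi=D_w\Psi[(\partial_x-i\xi)w]-\sum_j(\partial_{x_j}+\xi\partial_{\theta_j})\Psi.\tag{2.2}$$

At a given point $x$, choose $\xi=x/2t$. Then $2it(\partial_s-i\xi)w(s)=Jw(s)+(x-s)w(s)$. So if $\Psi$ vanishes to order $l\ge1$ at $w=0$, and $|x_j|\le Ct$,

$$|J\Psi|\le C\|w\|_\infty^{l-1}\Big((Jw)^\sharp+w^\sharp+t\|w\|_\infty\sum e_j\Big).\tag{2.3}$$

Finally, integrating $\partial_{x_i}\Psi$ shows that $\Psi$ has a limit $\Psi^j$ as $x_i\to-\infty$ for $i<j$ and $x_i\to+\infty$ for $i>j$. On $(x_{j-1},x_{j+1})$, the difference $\Psi-\Psi^j$ obeys (2.1) with the factor $e_{j-1}+e_{j+1}$.

**Step 2 (the Bäcklund transformation).** For the potential $w$ and $z_j=i\lambda_j/2$, the ratio $\gamma_j=\psi_1/\psi_2$ in (1.2) solves

$$\gamma_j'=\lambda_j\gamma_j+w+\bar w\gamma_j^2.\tag{2.4}$$

Define inductively $P_j$ as the orthogonal projection onto $D_{j-1}(z_j)\cdots D_1(z_j)(\gamma_j,1)^T$, where $D_i(z)=z-\bar z_i-(z_i-\bar z_i)P_i$. Set

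$$\mathcal B=w+2\sum_j\eta_j(P_j)_{12}.\tag{2.5}$$

We use the following classical facts (see [DP], [KT]). The function $\mathcal B$ does not depend on the order of the $z_j$. If $w$ solves cubic NLS and the $\gamma_j$ evolve by (1.2), then $\mathcal B$ solves cubic NLS. Every generic $u_0$ has the form (2.5), with $w$ a Schwartz function whose coefficient $a$ has no zeros in $\overline{\mathbb C}_+$, and with $\gamma_j(-\infty)=0$, $\gamma_j(+\infty)=\infty$.

For small $\|w\|_\infty$, prescribe a value of $\gamma_j$ of order one at a fixed point near $x_j$. Solve for $\gamma_j$ to the left, and for $1/\gamma_j$ to the right. Both are contraction equations with exponentially decaying kernels. For $w=0$, $\mathcal B$ is exponentially close to a sum of solitons, whose positions and phases are determined by the prescribed values. By the implicit function theorem we may fix these values by

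$$\operatorname{Im}\langle\mathcal B-Q_0(p_j),\partial_{\eta_j}Q_0(p_j)\rangle=\operatorname{Im}\langle\mathcal B-Q_0(p_j),\partial_{\xi_j}Q_0(p_j)\rangle=0.\tag{2.6}$$

The variables $x_j,\theta_j$ enter only through (2.6). By Step 1, $\mathcal B(w,p)$ is a local map.

Far to the left of $x_i$, the $i$th transformation linearizes at $w=0$ to the unimodular Fourier multiplier $(\partial+\bar\lambda_i)/(\partial-\lambda_i)$. Far to the right it linearizes to the reciprocal. Each is the identity plus an exponentially decaying kernel. Performing the $j$th transformation last, we see that $A_j:=D_w\mathcal B^j(0,p)$ is a product of such multipliers followed by the linearized one-soliton transformation.

To invert the latter, use the symmetries to take $p_j=(1,0,0)$, and let $S=\operatorname{sech}x$. Let $h_1+ih_2$, $\delta\eta+i\delta\xi$, $e^x(b_1+ib_2)$ and $f=f_1+if_2$ be the variations of $w,\lambda,\gamma$ and $\mathcal B$. Then

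$$\begin{aligned}b_1'&=\delta\eta+2h_1\cosh x,& f_1&=h_1+S\,\delta\eta+S'b_1,\\ b_2'&=\delta\xi-2h_2\sinh x,& f_2&=h_2+Sb_2.\end{aligned}\tag{2.7}$$

Eliminating $h$ gives $(S^2b_1)'=2Sf_1-S^2\delta\eta$ and $(S^2b_2)'=2S'f_2+S^2\delta\xi$. Since $S^2b_i\to0$ at $\pm\infty$, we get $\delta\eta=\int Sf_1$ and $\delta\xi=-\int S'f_2$, and we recover $b_i$ by integrating from the nearer infinity. Thus every bounded $f$ comes from exactly one $(h,\delta p_j)$, with $|h|\le Cf^\sharp$ and $|\delta p_j|\le C\int e_j|f|$.

These formulas and (2.6) also show that the range of $A_j$ is orthogonal, for the symplectic form $\operatorname{Im}\langle\cdot,\cdot\rangle$, to the span of $\partial_{p_j}Q_0$.

**Step 3 (coordinates).** Let $\Pi_j$ be the symplectic projection onto the span of $\partial_{p_j}Q_\varepsilon(p_j)$. By the last remark, $\Pi_jA_j=O(\varepsilon)$. Define

$$\mathcal V=\mathcal B+\varepsilon\mathcal C,\qquad \varepsilon\mathcal C=\sum_j\big(Q_\varepsilon(p_j)-Q_0(p_j)-\Pi_jA_jw\big).\tag{2.8}$$

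Then $\mathcal C$ is localized, $\mathcal V^j(0,p)=Q_\varepsilon(p_j)$, and $D_w\mathcal V^j(0,p)=(1-\Pi_j)A_j$.

Let $\mathcal M$ be $D\mathcal V$ with the columns $\partial_{\lambda_j}\mathcal V$ replaced by $\partial_{\lambda_j}Q_\varepsilon(p_j)$. For $w=0$ and $\varepsilon=0$, its limits $\mathcal M^j$ were inverted in Step 2. Take a partition of unity $\chi_j$ whose transitions lie in the middle thirds of the gaps. Then $\sum(\mathcal M^j)^{-1}\chi_j$ is an approximate right inverse of $\mathcal M$. Placing $\chi_j$ on the $w$-component of the output gives an approximate left inverse. The errors have exponentially decaying kernels and are exponentially small in the gaps.

By Neumann series, $\mathcal M$ is invertible on $\mathcal D$ for small $c$ and $\varepsilon$, and $\mathcal M^{-1}$ preserves local maps and localized maps. Since $D\mathcal V-\mathcal M$ is small, $\mathcal V$ is a local diffeomorphism. The same argument gives $|w|\le C(u-\mathcal V(0,p))^\sharp$ when $u=\mathcal V(w,p)$. Hence $\|w\|\le C$ for our solution, and by translation covariance $w$ is a Schwartz function.

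**Step 4 (the equations).** Write (1.1) as $u_t=\mathcal X_\varepsilon(u)$. The Bäcklund property says that

$$\mathcal X_0(\mathcal B)=D\mathcal B[\mathcal X_0(w),\,\omega(p)+\pi^0],$$

where $\pi^0$ has no $\lambda$-component. Differentiating (2.6) in time, and integrating by parts, shows that $\pi^0$ consists of local scalars. If $u=\mathcal V(w,p)$ and $F=iw_t+w_{xx}+2|w|^2w$, then

$$\begin{gathered}D\mathcal V[-iF,\ \dot p-\omega-\pi^0]=\varepsilon\mathcal G,\\ \varepsilon\mathcal G=\mathcal X_\varepsilon(\mathcal B+\varepsilon\mathcal C)-\mathcal X_0(\mathcal B)-\varepsilon D\mathcal C[\mathcal X_0(w),\omega+\pi^0].\end{gathered}\tag{2.9}$$

No derivative of $w$ occurs in $\mathcal G$. Indeed, $\mathcal C$ is affine in $w$ with smooth finite-dimensional range, and (2.2) removes the derivatives from $D_w\mathcal C[iw_{xx}]$. So $\mathcal G$ is a localized map plus $-ig(|b|^2)b$, where $b=\mathcal B(w,p)-\mathcal B(0,p)$. Applying $\mathcal M^{-1}$ gives

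$$F=\varepsilon\mathcal R+\dot\lambda\cdot\mathcal R',\qquad \dot p-\omega=\pi^0+\varepsilon\pi+\dot\lambda\cdot\pi'.\tag{2.10}$$

All coefficients are local. The map $\mathcal R$ is a localized map plus a local map vanishing to order five. At $w=0$, $\mathcal R'$ is localized, and $\mathcal R'$ and $\pi'$ are exponentially small.

Consider (2.10) in the one-soliton chart $\mathcal V^j$, with the other $\lambda_i$ frozen. There $w=0$, $\dot p_j=\omega(p_j)$ is an exact solution. The linearized flow about it preserves the span of $\partial_{p_j}Q_\varepsilon$. It therefore preserves the symplectic complement, which is the range of $D_w\mathcal V^j(0,p)$. So the linearized equation for $p_j$ does not involve $w$. This holds also for $\varepsilon=0$. Hence $\mathcal R^j(0,p)=0$, and the limits of $\pi_j^0$ and $\pi_j$ vanish to second order at $w=0$.

When the gaps are at least $ct$, (2.1) and (2.10) now give (1.19). Let $F_0$ consist of $\dot\lambda\cdot(\mathcal R'(w,p)-\mathcal R'(0,p))$ and the fifth-order part of $\varepsilon\mathcal R$. By (1.13), $\dot\lambda=O(t^{-3/2})$, so (2.3) gives (1.18) for $F_0$.

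The rest of $F$ is $\varepsilon\sum_jD_w\mathcal R^j(0,p)w$ plus localized Taylor remainders and exponentially small terms. By (2.1) and (2.2), these have norm at most $C\varepsilon(n^2+e^{-ct})=O(t^{-3/2})$ in $H^1_{+,j}$, once they are split among the solitons by a partition of unity.

**Step 5 (removal of $\bar w$).** Write $w=e^{i\theta_j+i\xi_j(x-x_j)}f(t,x-x_j)$, with $\dot p_j=\omega(p_j)$. The linear equation at the $j$th soliton becomes

$$if_t=(H+\varepsilon K^+)f+\varepsilon K^-\bar f,\qquad H=\eta_j^2-\partial_x^2.$$

The operators $K^\pm$ are complex linear and depend only on $\lambda$. By (2.1) and (2.2) they map $H^1_-$ to $H^1_+$. The substitution $f=\tilde f+B\bar{\tilde f}$ gives $i\tilde f_t=(H+\varepsilon K)\tilde f$, provided that

$$K=K^++K^-\bar B,\qquad HB+BH=-\varepsilon(K^-+K^+B+B\bar K).\tag{2.11}$$

The inverse of $B\mapsto HB+BH$ is $\int_0^\infty e^{-sH}(\cdot)e^{-sH}ds$, and $e^{-sH}$ decays exponentially on $H^1_\pm$. So (2.11) has a solution $B=O(\varepsilon):H^1_-\to H^1_+$, by contraction. The same argument works with a larger weight exponent, for $\lambda$-derivatives, and for commutators with $\partial_x$. Thus, in the original frame, $B$ and $K$ give operators $B_j$ and $K_j$ whose $p$-derivatives obey the same bounds.

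Set $\mathcal U_\varepsilon(w,p)=\mathcal V(w+\sum B_j\bar w,p)$. The substitution changes $X$ by $O(\varepsilon tn)=O(t^{1/4})$, so Step 4 applies. Apart from replacing the linear terms by $\varepsilon K_jw$, it adds only terms of size $O(\varepsilon n^3+t^{-3/2})$ in $H^1_{+,j}$. This proves (1.16), (1.18) and (1.19).

**Step 6 (proof of (1.17)).** By symmetry take $\lambda_j=1$. Solve $\varphi''=\varepsilon K\varphi$, with $\varphi\to1$ at $-\infty$, by iteration in $H^1_-$. Then $\varphi'(+\infty)=\varepsilon\langle K1,1\rangle+O(\varepsilon^2)$.

The map $D_w\mathcal U_\varepsilon^j(0,p)$ sends $\varphi$ to a solution $a+e^{2it}\bar b$ of (1.1) linearized at $e^{it}Q_{\varepsilon,1}$. Thus

$$a''+V_1a+V_2b=0,\qquad b''-2b+V_1b+V_2a=0,$$

where $V_1-V_2=2Q^2-\varepsilon g(Q^2)$ and $V_1+V_2=6Q^2-\varepsilon(g+2Q^2g')(Q^2)$. The function $b$ decays, and $a'(-\infty)=0$. Also $a'(+\infty)=\mathsf m\,\varphi'(+\infty)$, where $|\mathsf m|=1$ is the value at zero frequency of the multiplier in Step 2. Taking $h$ constant in (2.7), we find

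$$(a,b)=\mathsf m\,(1-S^2,-S^2)+O(\varepsilon)\quad\text{in }H^1_-.$$

Write $s=S^2$ and $Q=S+\varepsilon Q_1+O(\varepsilon^2)$. Then $\mathcal LQ_1=g(s)S$, where $\mathcal L=\partial^2-1+6S^2$. The Wronskian of $(a,b)$ with $(1-S^2,-S^2)$ gives

$$\langle K1,1\rangle=-\frac12\int\Big[(12SQ_1-g-2sg')(1-2s)^2+4SQ_1-g\Big]dx+O(\varepsilon).$$

Now $12S(1-2s)^2+4S=\mathcal L(12S+8xS'-8S^3)$, and $\int 2xgSS'=-\int G$. So the main term equals

$$\int\big[s(1-2s)^2g'+(1-8s+6s^2)g+2G\big]dx .$$

This integrand differs from that of (1.5) by $\partial_x[(2sg-2G/s)\tanh x]$, which integrates to zero. $\square$

## 3. A priori estimates

We work on an interval $I=[T,T']$, $T'\le\Lambda T$, on which (1.12) holds. Here $\Lambda\ge2$ is fixed, $T$ is large and $\varepsilon$ is small. Constants may depend on $M$ and $\Lambda$. A subscript $*$ denotes the supremum over $I$, and $\ell=\log^2T$.

The *$j$th frame* is obtained by the Galilean transformation and translation that make $\xi_j(T)=x_j(T)=0$. In this frame $J=x+b+2it\partial_x$, with $|b|\le\ell$.

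**Lemma 3.1.** *In the $j$th frame, $\xi_j$ and $\dot x_j$ are $O(1/T)$ on $I$. In particular, $x_j-2\xi_jt$ changes by $O(1)$ on $I$.*

*Proof.* Let $\varrho=u-\sum Q_\varepsilon(p_i)$, so $\varrho=O(T^{-1/2})$. By (2.3), on $|x|\le2\sqrt T$ the derivative $\varrho_x$ is a sum of a term that is $O(T^{-3/4})$ in $L^2$ and a term $O(T^{-1/2}e_j)$.

Let $P=\int\chi(x/\sqrt T)\operatorname{Im}\bar uu_x$, where $\chi=1$ on $[-1,1]$ and $\chi$ is supported in $[-2,2]$. Local conservation of momentum reads

$$\partial_t\operatorname{Im}\bar uu_x=\partial_x\big(-2|u_x|^2+\tfrac12\partial_x^2|u|^2+O(|u|^4)\big).$$

As long as $|x_j|\le\sqrt T/2$, it gives $\dot P=O(T^{-2})$. By (2.8), the part of $\varrho$ that is linear in $w$ is symplectically orthogonal to $\partial_xQ_\varepsilon(p_j)$, up to an exponentially small error. So $P=\xi_j\|Q_\varepsilon(p_j)\|^2+O(1/T)$. Hence $\xi_j=O(1/T)$, and $\dot x_j=O(1/T)$ by (1.19). By continuity these bounds hold on all of $I$. $\square$

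Define

$$\mathcal N=\int_I\operatorname{Im}\int v^2\bar v_y^2\,dy\,\frac{dt}t,\qquad \mathcal F=T^{1/4}\sum_j\int_I\|\varepsilon K_jw+F_j\|_{L^1}\,dt.$$

**Proposition 3.2.** *(i) If $\varepsilon^2T\le1$ and $B=\varepsilon T^{1/2}X_*+\varepsilon T^{3/4}+\ell$, then*

$$\mathcal F=O(B),\qquad X^2\big|_T^{T'}=-16\mathcal N+O\big(B(X_*+B)\big).\tag{3.3}$$

*(ii) If $\varepsilon^2T$ is bounded below by a fixed positive constant, then*

$$\mathcal F\le CE_*+O(\ell),\qquad \int_In^2dt=O\big(\varepsilon^{-2}T^{-3/2}(E_*+\ell)^2\big),\tag{3.4}$$

$$E^2\big|_T^{T'}\le-16\mathcal N+\min\Big(\int_IE^2\frac{dt}t,\ \frac{CE_*^2}{\varepsilon T^{1/2}}\Big)+o(1)E_*^2+O(\ell E_*+\ell^2).\tag{3.5}$$

*Proof.* **Step 1 (norms).** Extend functions on $I$ by zero. On the line $\operatorname{Im}\tau=-1/T$, put

$$\hat f(\tau)=\int e^{-i\tau t}f\,dt,\qquad \mu=\min(1,|\tau|^{1/4}),\qquad \|f\|_\pm=\|\mu^{\pm1}\hat f\|_{L^2_\tau}.$$

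A second subscript indicates the spatial norm. We have $\|f\|_+\le C\|f\|_{L^2_t}\le CT^{1/4}\|f\|_+$ and $\|f\|_-\le CT^{1/4}\|f\|_{L^2_t}$.

The weights $\mu^{\pm2}$ are $A_2$ weights, uniformly in $T$. By the Hunt–Muckenhoupt–Wheeden theorem, multiplication by the indicator of a time interval is bounded in both norms. Hence so is multiplication by any operator-valued function of bounded variation. In particular $|\int_I f\bar h\,dt|\le C\|f\|_+\|h\|_-$.

Work in the $j$th frame, with weights centered at $0$, and write $K=K_j$, $\kappa=\varepsilon k_j$. By Lemma 3.1 and (1.19), $K$ has norm and total variation $O(1)$ on $I$. By (1.17), $\langle K1,1\rangle-k_j$ has size $o(1)$. It depends only on $\lambda$, so its total variation is also $o(1)$.

Fix a real $\phi\in C_c^\infty$ with integral one, and set

$$h=Jw,\quad U=tw,\quad \alpha=\langle U,\phi\rangle,\quad U'=U-\alpha,\quad \Phi=2i(\varepsilon KU+tF_j),\quad Z=h_x-\Phi.$$

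For $|x|\le cT$ the other solitons contribute exponentially small terms, which we omit. There

$$ih_t+h_{xx}=J(F_0-2|w|^2w)+\frac{x+b}{2it}\Phi+\Phi_x,\tag{3.6}$$

and $J(|w|^2w)=2|w|^2h-w^2\bar h$. By (1.16), $Z=2U_t+\rho$, where

$$\begin{aligned}\rho&=-w+(x+b)w_x+2it(F_0-2|w|^2w)\\&=-\big(1+4i|\alpha|^2/t\big)\alpha/t+O_{L^2_-}(\ell T^{-3/4}).\end{aligned}\tag{3.7}$$

Define

$$Y=\|h\|_{+,L^2_-}+\|Z\|_{-,H^{-1}_-},\qquad \Gamma=\varepsilon\|\alpha\|_+,\qquad \Xi=\Gamma+\varepsilon Y+\ell.$$

Since $2iU_x=h-(x+b)w$, Poincaré's inequality for the exponential weight gives

$$\begin{gathered}\|U'\|_{+,H^1_-}=O(Y+\ell),\qquad \|\Phi\|_{+,H^1_+}=O(\Xi),\\ \|\rho\|_{-,L^2_-}\le CT^{-1/4}\alpha_*+O(\ell).\end{gathered}\tag{3.8}$$

Also $\|U'(t)\|_{H^1_-}=O(X+1)$ for each $t$.

**Step 2 (local smoothing).** Multiply $h$ by $1_I(t)$ and by a cutoff $\chi$ to $|x|\le cT$, and keep the same name. By (3.6), $ih_t+h_{xx}=f+\partial_x(\Phi+\Phi')$, where $\Phi'=2\chi_xJw$ and $f$ is an $L^2$-valued measure in $t$. We have $\|\Phi'\|_{L^2_tL^1_x}\le CX_*$, and the total mass of $f$ satisfies

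$$|f|\le CX_*+o(1)\Xi+O(1).$$

Let $R=(\partial_x^2-\tau)^{-1}$. Its kernel is $-e^{-\sqrt\tau|x-x'|}/2\sqrt\tau$, with $\operatorname{Re}\sqrt\tau>0$. Up to terms that are exponentially small in the weighted norms,

$$\hat h=R\hat f+\partial_xR(\hat\Phi+\hat\Phi'),\qquad \hat Z=\partial_xR\hat f+\tau R(\hat\Phi+\hat\Phi').\tag{3.9}$$

We use Kato's smoothing estimate in the form

$$\sup_x\int\big(|\tau|^{1/2}|R\hat f|^2+|\tau|^{-1/2}|\partial_xR\hat f|^2\big)|d\tau|\le C|f|^2.\tag{3.10}$$

For $f$ concentrated at one time, (3.10) says that Laplace transforms of $L^2(0,\infty)$ functions are square integrable along the hyperbola traced by $\sqrt\tau$. This is Carleson's embedding theorem. The general case follows by superposition.

The kernels of $\partial_xR$ and $\tau R$ are bounded by $1$ and $|\tau|^{1/2}$. For $|\tau|\ge1$ we estimate $\hat Z$ in $H^{-1}_-$ directly from $Z=h_x-\Phi$. We obtain $Y\le C(X_*+|f|)+O(\Xi)$, and hence

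$$Y=O(X_*+\Gamma+\ell).\tag{3.11}$$

**Step 3 (the sign of $k_j$).** Let $\Theta=\min(1,\varepsilon T^{1/2})$. We claim that

$$\Gamma\le C\Theta X_*+C(\varepsilon\Theta)^{1/2}\alpha_*+O(\ell).\tag{3.12}$$

From $Z=2U_t+\rho$ we get $2i\tau\hat\alpha=\langle\hat Z-\hat\rho,\phi\rangle+e_0$, where $|e_0|\le C\alpha_*$ comes from the endpoints of $I$. So the frequencies $|\tau|\ge1$ contribute at most $C\varepsilon(Y+\|\rho\|_{-,L^2_-}+\alpha_*)$ to $\Gamma$.

For $|\tau|\le1$, the kernel of $\tau R$ is $-\frac12\sqrt\tau+O(|\tau||x-x'|)$. Moreover, $\int\Phi\,dx-2i\kappa\alpha$ has $\|\cdot\|_+$ norm $o(1)\Gamma+O(\varepsilon Y+\ell)$. Inserting (3.9), we find

$$i\sqrt\tau\,(2\sqrt\tau+\kappa)\,\hat\alpha=e_0+e_1+O\big(|\tau|\,\|\hat\Phi\|_{L^2_+}\big),$$

$$\|\mu^{-1}e_1\|_{L^2(|\tau|\le1)}\le CX_*+CT^{-1/4}\alpha_*+o(1)\Gamma+O(\varepsilon Y+\ell).$$

Because $\kappa>0$, we have $|2\sqrt\tau+\kappa|\ge c(|\tau|^{1/2}+\varepsilon)$. Divide, and multiply by $\varepsilon\mu$. The term $e_1$ acquires the factor $C\varepsilon/(|\tau|^{1/2}+\varepsilon)\le C\Theta$. The last term contributes $O(\varepsilon\Xi)$. For $e_0$ we use

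$$\varepsilon^2\int|\tau|^{-1/2}(|\tau|^{1/2}+\varepsilon)^{-2}|d\tau|\le C\varepsilon\Theta.$$

Since $\Theta T^{-1/4}\le(\varepsilon\Theta)^{1/2}$ and $\varepsilon=o(1)\Theta$, (3.11) now gives (3.12).

**Step 4 (energy).** In the $j$th frame, $t\|w\|_{H^1_{-,j}}\le C|\alpha|+O(\|U'\|_{H^1_-})$. Thus the $j$th soliton contributes at most $C\Gamma+O(\varepsilon Y+\ell)$ to $\mathcal F$. Together with (3.8), (3.11) and (3.12), this proves (3.4) and the first part of (3.3). Here we use $\alpha_*\le CT^{1/2}$ in case (i), and $|\alpha-tw(t,x_j)|=O(X+1)$ in case (ii).

Next, $\operatorname{Im}\langle\Phi_x,h\rangle=-\operatorname{Im}\langle\Phi,Z\rangle$. Summing over the solitons, each in its own frame,

$$X^2\big|_T^{T'}=-16\mathcal N-2\sum_j\operatorname{Im}\int_I\langle\Phi,Z\rangle dt+\Big(o(1)\sum_j\Xi+O(1)\Big)X_*.\tag{3.13}$$

Each integral is $O(\Xi Y)$, which completes (3.3).

In case (ii), $\Gamma$, $Y$, $\|\rho\|_{-,L^2_-}$, and hence $\|U_t\|_{-,H^{-1}_-}$, are all $O(E_*+\ell)$. The part of $\Phi$ coming from $F_j$ contributes $O(Y)$. There remains $-4\varepsilon\operatorname{Re}\int_I\langle KU,2U_t+\rho\rangle dt$, in which we insert $U=\alpha+U'$.

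The terms containing $KU'$ are $O(\varepsilon)(E_*+\ell)^2$, by (3.8). In $\varepsilon\int\alpha\langle K1,U'_t\rangle dt$ we integrate by parts in time. The result is $O(\varepsilon)(E_*+\ell)^2+O(\varepsilon\alpha_*(X_*+1))=o(1)(E_*+\ell)^2$. By (3.7), and because $\langle K1,1\rangle-k_j$ is small in size and variation, the other terms equal

$$-4\kappa|\alpha|^2\Big|_T^{T'}+4\kappa\int_I|\alpha|^2\frac{dt}t$$

up to the errors allowed in (3.5). The last integral is at most $C\Gamma^2/(\varepsilon T^{1/2})$. Replacing $\alpha$ by $tw(t,x_j)$ also costs only an allowed error. This proves (3.5). $\square$

We turn to the long-range term. If $iw_t+w_{xx}+2|w|^2w=F$, then

$$iv_t+t^{-2}v_{yy}+2t^{-1}|v|^2v=f,\qquad f=t^{1/2}e^{-ity^2/4}F(t,ty).\tag{3.14}$$

Let $\operatorname{osc}v(t)$ be the supremum of $|v(t,y)-v(t,y')|$ over $|y-y'|\le t^{-1/2}$, so that $\operatorname{osc}v\le t^{-1/4}X$. As in [IT], put $\tilde v=v*\phi_t$, where $\phi_t=t^{1/2}\phi(t^{1/2}\cdot)$ and $\phi\ge0$ is supported in $[-1,1]$ with integral one. Then $|v-\tilde v|\le\operatorname{osc}v$, and

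$$\big|i\tilde v_t+2t^{-1}|\tilde v|^2\tilde v\big|\le Ct^{-1}\operatorname{osc}v+|f*\phi_t|.\tag{3.15}$$

The right side also bounds $|\partial_t|\tilde v||$. For (1.16), $\int_I|f*\phi_t|dt\le CT^{-1/4}\mathcal F+O(T^{-1/2})$.

Call $v$ *$\sigma$-flat* on $I$ if $\operatorname{osc}v(T)\le\sigma$ and

$$|v(t,y)-v(T,y)(t/T)^{2i|v(T,y)|^2}|\le\sigma\qquad\text{on }I\times\mathbb R.$$

The scaling $v(Tt,T^{-1/2}y)$ preserves flatness and the form of (3.14), and reduces matters to $T=1$.

The next lemma replaces the Gronwall factor $\Lambda^{CM^2}$ by a logarithm. Its proof follows the frequency splitting of Shen and Wu [SW]; the constant-coefficient mechanism goes back to Banica and Vega [BV]. We need a version that allows singular forcing.

**Lemma 3.16.** *There is $C_0$, depending only on $M$, with the following property. Given $\Lambda\ge2$ and $\vartheta>0$, there are $\sigma,C>0$ such that if $V,V'$ are bounded by $M$ and $\sigma$-flat on $I=[1,T']\subset[1,\Lambda]$, and*

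$$ih_t+t^{-2}h_{yy}+2t^{-1}\big((|V|^2+|V'|^2)h+VV'\bar h\big)=f_1+f_2,\tag{3.17}$$

*with $f_2$ supported where $|V(1,y)|\le\sigma$, then*

$$\Big|\int_I\operatorname{Im}\int VV'\bar h^2\,dy\frac{dt}t\Big|\le C_0\log^2\!\Lambda\,\|h(1)\|^2+\vartheta\big(h_*^2+|f_2|^2\big)+C|f_1|^2.\tag{3.18}$$

*Here $h_*=\sup_I\|h\|$, and $|f_i|$ is the norm in $L^1(I;H^{-7/4})$.*

*Proof.* Let $A,A'$ be mollifications of $V(1),V'(1)$ at unit scale. Put $P=2(|A|^2+|A'|^2)$ and $S=2AA't^{iP}$, so that $|S|\le P/2$. The $y$-derivatives of $P$ and $S$ are $O(\sigma)$. We may replace the potential term in (3.17) by $t^{-1}(Ph+S\bar h)$, and $2VV'$ in (3.18) by $S$. This adds $O(\sigma)h_*$ to $|f_1|$ and $O(\sigma)h_*^2$ to (3.18).

*High frequencies.* Let $D=-i\partial_y$, let $\chi$ be a smooth even cutoff to $|D|\le2\Omega$, equal to one for $|D|\le\Omega$, and let $\mathsf n=(1-\chi^2)D^{-2}$. The equation gives

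$$\frac d{dt}\int tS\,\bar h\,\mathsf n\bar h=\frac{2i}t\int S\big(\bar h^2-(\chi\bar h)^2\big)+O(\Omega^{-2}+\sigma)\|h\|^2+O(\Omega^{-1/4})\|h\|\,\|f_1+f_2\|_{H^{-7/4}}.$$

The integral on the left is $O(\Omega^{-2})\|h\|^2$. For large $\Omega$, we may therefore replace $h$ by $\chi h$ in (3.18).

*Constant coefficients.* Suppose $A,A'$ are constant and there is no forcing. Remove the factor $t^{iP/2}$ and a constant phase from $h$. The Fourier transforms $a,b$ of the real and imaginary parts satisfy

$$\dot a=(\xi^2t^{-2}-p_-t^{-1})b,\qquad \dot b=-(\xi^2t^{-2}-p_+t^{-1})a,\qquad p_\pm=P/2\pm|S|\ge0.$$

For $t\le\xi^2/(2p_++1)$, the form $(1-p_+t\xi^{-2})|a|^2+(1-p_-t\xi^{-2})|b|^2$ is coercive and nonincreasing. From there to $t=\xi^2$, Gronwall's inequality costs a constant. For $t\ge\xi^2$, the system without the $\xi^2$ terms has propagator at most $C(1+\log(t/s))$. Since $\int_s^\infty\xi^2t^{-2}(1+\log(t/s))dt\le2$ for $s\ge\xi^2$, the same bound holds with these terms. So the $L^2$ propagator on $[1,\Lambda]$ is at most $C(M)\log\Lambda$.

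*Low frequencies.* Take $\sum\phi_l^2=1$, with $\phi_l$ supported in intervals of length $2R$ and $|\phi_l^{(i)}|\le CR^{-i}$. On intervals within distance $R$ of $\{|V(1)|\le\sigma\}$ we have $S=O(R\sigma)$, so these contribute $O(R\sigma)h_*^2$. On each other interval, $h_l=\phi_l\chi h$ solves the equation with frozen coefficients $P_l,S_l$ and a forcing $e_l$, where

$$\int_I\Big(\sum_l\|e_l\|^2\Big)^{1/2}dt\le C_\Omega\big((R^{-1}+R\sigma)h_*+|f_1|+R^{-1}|f_2|\big).$$

Now $\frac d{dt}\|h_l\|^2=-2t^{-1}\operatorname{Im}\int S_l\bar h_l^2+2\operatorname{Im}\langle e_l,h_l\rangle$. Integrate, sum in $l$, and bound $\sum\|h_l(T')\|^2$ by Duhamel's formula. Choosing $\Omega$ large, then $R$ large, then $\sigma$ small gives (3.18). $\square$

**Proposition 3.19.** *Given $M$, there are $\Lambda\ge2$ and $\sigma>0$, independent of $L$, such that the following holds if (1.12) and $\operatorname{osc}v\le\sigma$ hold on $I$.*

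*(i) If $\varepsilon^2T\le\sigma$ and $L=1$, then $X_*\le\Lambda^{\beta/2}X(T)+O(\varepsilon T^{3/4}+\ell)$.*

*(ii) If $\varepsilon^2T\ge1/\sigma$, and $|v(t,x_j/t)|\le\sigma$ on $I$ for all $j$, then $E_*\le\Lambda^{\beta/2}E(T)+O(\ell)$.*

*Proof.* The function $T^{-1/4}v_y(Tt,T^{-1/2}y)$ solves (3.17), with $V=V'$ the rescaled $v$. The forcing from $F_0$ has norm $O(1)$. Since $\partial_yL^1\subset H^{-7/4}$, the remaining forcing has norm at most $C\mathcal F$. Up to exponentially small errors, it is supported within distance one of the points $T^{-1/2}x_j(T)$.

In case (i), (3.3) and (3.15) show that $v$ is as flat as we wish when $\sigma$ is small. Put all the forcing into $f_1$.

In case (ii), $v$ is at most $C\sigma$ near these points, and away from them (3.15) does not see the concentrated forcing. So $v$ is again flat. Put the concentrated forcing into $f_2$.

Insert (3.18) into (3.3) or (3.5), on every subinterval $[T,T'']$. Choose $\Lambda$ with $4(1+4C_0\log^2\Lambda)\le\Lambda^\beta$, then $\vartheta$, then $\sigma$, and absorb the small multiples of $X_*^2$ or $E_*^2$. These choices do not involve $L$, because the constants $C$ in (3.4) and (3.5) do not. $\square$

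Our last estimate concerns the normalized RHP on $\mathbb R$

$$m_+=m_-\begin{pmatrix}1+|r|^2&\bar re^{-i\theta}\\re^{i\theta}&1\end{pmatrix},\qquad\theta=2xz+4tz^2.\tag{3.20}$$

Let $w=2i\lim_{z\to i\infty}zm_{12}$, and define $v$ by (1.11). The jump matrix is Hermitian, with eigenvalues between $(2+\|r\|_\infty^2)^{-1}$ and $2+\|r\|_\infty^2$. The proof of [DZ3, Proposition 3.2] therefore shows that the inhomogeneous RHP is uniquely solvable in $L^2$, with a bound depending only on $\|r\|_\infty$.

**Lemma 3.21.** *Suppose $r$ lies in the Hardy class $H^2$ of the strip $|\operatorname{Im}z|<d$, with $|r|\le R$ there and $\|r'\|_{L^2(\mathbb R)}\le Rd^{-1/2}$. Suppose $D=dt^{1/2}\ge D_0>0$. Then*

$$\|v(t)\|_\infty\le C,\qquad \operatorname{osc}v(t)\le CD^{-1/2},$$

*and $|v(t,0)|\le CD^{-1}$ if $r(0)=0$. The constant depends only on $R$ and $D_0$.*

*Proof.* We use the steepest descent method of [DZ1]. Put $z=-y/4+t^{-1/2}\zeta$ and $\rho(\zeta)=r(z)$. After a constant conjugation, $v=2i\lim\zeta m_{12}$ for the problem with coefficient $\rho$ and phase $4\zeta^2$.

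Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $1$ for $\zeta\le-1$ and to $0$ for $\zeta\ge1$. Let $\log\Delta$ be the Cauchy transform of $\chi\log(1+|\rho|^2)$. Then $|\Delta|^{\pm1}\le(1+R^2)^{1/2}$. For $|\zeta|>1$, the jump of $m\Delta^{-\sigma_3}$ factors into two unipotent triangular matrices.

Write $\rho^*(\zeta)=\overline{\rho(\bar\zeta)}$. Choose $h_0\le\min(1,D_0/2)$, depending only on $R$ and $D_0$, so that $|1+\rho\rho^*|\ge\frac12$ for $|\operatorname{Im}\zeta|\le h_0$. Move the triangular factors to four curves which leave $\pm1$ at angle $\pi/4$ to the real axis and then follow $\operatorname{Im}\zeta=\pm h_0$. On the union $\Sigma$ of these curves and $[-1,1]$, the new jump $\hat{\mathsf v}$ satisfies

$$|\hat{\mathsf v}-I|\le C(|\rho|+|\rho^*|)e^{-c|\zeta|}.$$

We have multiplied $m$ by a piecewise analytic matrix which is bounded, together with its inverse, by $C$. Such a multiplication carries solutions of inhomogeneous RHP's to solutions of inhomogeneous RHP's (cf. [DZ3, Lemma 3.41]). So the uniform $L^2$ bound holds on $\Sigma$. By the resolvent identity, $v=-\pi^{-1}\int_\Sigma(\hat m_-(\hat{\mathsf v}-I))_{12}\,d\zeta$ is a Lipschitz function of $\hat{\mathsf v}-I\in L^1\cap L^\infty$ among such jumps. This proves the first bound. It also proves the last, since in that case $|\rho|\le C|\zeta|/D$.

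Changing $y$ by at most $t^{-1/2}$ translates $\rho$ by at most $1/4$. This changes $\rho$ on $\Sigma$ by at most $C/D$. It changes $\chi\log(1+|\rho|^2)$ in $H^1$, and hence $\Delta$ uniformly, by at most $C\|\rho'\|\le CD^{-1/2}$. The second bound follows. $\square$

## 4. Proof of Theorem 1.6

For small $\varepsilon$, conservation of mass and energy and a continuity argument give $\|u(t)\|_{H^1}\le C$. So $u$ is global, it stays in $\mathcal S$, and $\|xu(t)\|\le C(1+t)$.

**Step 1 (the integrable flow).** Let $u^0$ be the solution for $\varepsilon=0$. It is the Bäcklund transform of a solution $w^0$ without solitons, and $w^0$ is given by (3.20) with $r\in\mathcal S$.

At time $t$, replace $r$ by its smooth Fourier truncation to frequencies at most $t^{1/4}$. This changes $r$ in $L^1\cap L^\infty$, and hence $w^0$ uniformly, by $O(t^{-10})$. Lemma 3.21 applies with $d=t^{-1/4}$. So $v^0$ is bounded and $\operatorname{osc}v^0\to0$. By (3.15), $v^0$ becomes arbitrarily flat. Since $X^2|_T^{T'}=-16\mathcal N$ for $w^0$, iterating Lemma 3.16 without forcing gives

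$$\|v^0(t)\|_\infty\le M_0,\qquad \|Jw^0(t)\|\le Ct^\beta\qquad(t\ge1).\tag{4.1}$$

For large $t$, (2.4) shows that $|\gamma_j|=1$ at exactly one point. By (1.2), this point has velocity $2\xi_j^0+O(\|w^0\|_{W^{1,\infty}})$. The error tends to zero, because $\|w^0\|_\infty\to0$ and the conservation laws bound $w^0$ in $H^2$. So for large $t$, $u^0=\mathcal B(w^0,p^0)$ with $(w^0,p^0)\in\mathcal D$ and $x_j^0/t\to2\xi_j^0$. The proof of (1.19) then gives $x_j^0-2\xi_j^0t=O(\log t)$.

**Step 2 (times $t\le\tau_1\varepsilon^{-2}$).** Fix a large $T_0$. Since $u(T_0)=u^0(T_0)+O(\varepsilon)$ in $\mathcal S$, for small $\varepsilon$ we can write $u(T_0)=\mathcal U_\varepsilon(w,p)$. Here $p-p^0=O(\varepsilon)$, $w\to w^0$ uniformly, and $Jw\to Jw^0$ in $L^2$. The representation $u=\mathcal U_\varepsilon(w,p)$ continues as long as (1.12) holds.

Take $M=M_0+1$, $L=1$ and $t_1=\tau_1\varepsilon^{-2}$, with $\tau_1$ small. As long as $t\le t_1$, (1.12) holds and $\operatorname{osc}v\le\sigma$, we may iterate Proposition 3.19(i). With (3.3) and (3.15), this gives

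$$X\le C(t^\beta+\varepsilon t^{3/4}),\qquad \big||v(t,y)|-|v(T,y)|\big|\le C(T^{\beta-1/4}+\varepsilon t^{1/2})\tag{4.2}$$

for $T_0\le T\le t$, with $C$ independent of $T_0$ and $\tau_1$. Also $E\le X+C(\varepsilon t)^{1/2}$. For $T_0$ large and $\tau_1$ small, these bounds improve the assumptions on $\operatorname{osc}v$, $\|v\|_\infty$ and $E$.

By (1.13) and (1.19), $\dot\lambda=O(\min(\varepsilon/t,t^{-3/2}))$. Hence $\lambda-\lambda^0=O(\varepsilon\log(1/\varepsilon))$. By Lemma 3.1, $x_j-2\xi_jt=O(\log t)$. This improves the last two conditions in (1.12), here and also at all later times, so we do not mention them again. Thus (4.2) holds up to $t_1$. From now on $T_0$ and $\tau_1$ are fixed.

The times of order $\varepsilon^{-2}$ are governed by the following problem.

(4.3) **Model Problem.** Given $k\ge0$, consider bounded continuous weak solutions, on $(0,\tau]\times\mathbb R$, of

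$$iV_t+t^{-2}V_{yy}+2t^{-1}|V|^2V=kt^{-1}\delta(y)V,\qquad \sup_{t\le\tau}t^{-3/4}\|V_y(t)\|<\infty.$$

**Proposition 4.4.** *There is $C_1=C_1(k,M_0,\tau_1)$ such that every solution of (4.3) with $\limsup_{t\to0}|V(t,0)|\le M_0+1$ satisfies*

$$\|V(t)\|_\infty\le C_1,\qquad \operatorname{osc}V(t)+k|V(t,0)|\le C_1t^{-1/4}\qquad(\tau_1\le t\le\tau).$$

**Step 3 (times of order $\varepsilon^{-2}$).** Let $C_1\ge M_0+1$ serve for $k=0,k_1,\dots,k_N$. Put $M=C_1+3$, and take $\Lambda,\sigma$ from Proposition 3.19. Choose $\tau_2\ge\max(\tau_1,1/\sigma)$ so large that, for $t\ge\tau_2$, Proposition 4.4 bounds $\operatorname{osc}V$ by $\sigma/4$, and also $|V(t,0)|$ when $k=k_j$. Let $t_i=\tau_i\varepsilon^{-2}$.

We claim that for any fixed $L\ge1$ and $\tau_3>\tau_2$, and for small $\varepsilon$, if (1.12) holds up to a time $t\in[t_1,t_3]$, then

$$\|v(t)\|_\infty\le C_1+1,\qquad\text{and}\qquad \operatorname{osc}v(t),\ |v(t,x_j/t)|\le\sigma/2\ \text{ if }t\ge t_2.\tag{4.5}$$

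Suppose that (4.5) fails at points $(t_\varepsilon,y_\varepsilon)$, along a sequence $\varepsilon\to0$. Pass to a subsequence. If $\varepsilon^{-1}(y_\varepsilon-x_j(t_\varepsilon)/t_\varepsilon)$ is bounded for some $j$, put $c_\varepsilon=x_j(t_\varepsilon)/t_\varepsilon$ and $k=k_j$. Otherwise we may assume that all these quantities tend to infinity in modulus, and we put $c_\varepsilon=y_\varepsilon$ and $k=0$.

Let $V^\varepsilon(t,y)=v(\varepsilon^{-2}t,c_\varepsilon+\varepsilon y)$. These functions are bounded by $M$, and $\|V_y^\varepsilon\|\le Lt^{1/4}$. By (4.2),

$$\|V^\varepsilon_y\|\le C(\varepsilon^{1/2-2\beta}t^\beta+t^{3/4})\qquad(t\le\tau_1).$$

By (1.17), the contribution of $\varepsilon K_jw$ to $f$ in (3.14) has integral $\varepsilon t^{-1}(k_jv(t,x_j/t)+o(1))$. It has $L^1$ norm $O(\varepsilon/t)$ and is concentrated within $O(1/t)$ of $y=x_j/t$. By Lemma 3.1, this point moves by $o(\varepsilon)$ on compact intervals of rescaled time. By (1.18), $F_0$ and $F_j$ disappear in the limit.

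Hence $V_t^\varepsilon$ is locally bounded in $H^{-1}$, the $V^\varepsilon$ are locally equicontinuous, and a subsequence converges locally uniformly to a solution of (4.3). This contradicts Proposition 4.4, and (4.5) follows.

**Step 4 (closing the bootstrap).** We have $16|\mathcal N|\le4M^2\int_IX^2dt/t$, and the errors in (3.5) are $o(T^{1/2})$. Since $E(t_1)\le t_1^{1/4}$, Gronwall's inequality gives $E\le L_1t^{1/4}$ on $[t_1,t_2]$ for small $\varepsilon$, with $L_1\ge1$ independent of $L$.

For $t\ge t_2$, as long as its hypotheses hold, Proposition 3.19(ii) gives

$$t^{-1/4}E(t)\le C_2L_1(t_2/t)^{1/4-\beta},\tag{4.6}$$

with $C_2\ge1$ independent of $L$. Fix $L=2C_2L_1$. Then (4.5) and (4.6) improve all the hypotheses up to $t_3$.

For $t\ge t_3$, both $\operatorname{osc}v$ and $|v(t,x_j/t)|$ are at most $Ct^{-1/4}E$. By (3.4), (3.15) and (4.6),

$$\|v(t)\|_\infty\le C_1+1+CL(\tau_2/\tau_3)^{1/4-\beta}+o(1).$$

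Choose $\tau_3$ large, and finally $\varepsilon_0$ small. Then all the hypotheses are improved for all time. So (1.12) and (4.6) hold up to $t=\infty$. This proves (1.7), and $E\le C_\varepsilon t^\beta$.

**Step 5 (asymptotics).** Constants may now depend on $\varepsilon$. By (3.4), $\int_t^\infty n^2=O(t^{2\beta-3/2})$. Integrating (1.19) gives $\lambda_j-\lambda_j^+=O(t^{2\beta-3/2})$, and then the first bound in (1.9). The second was obtained in Step 2.

The right side of (3.15) has integral $O(t^{\beta-1/4})$ over $[t,\infty)$. Integrating first the equation for $|\tilde v|$, and then that for $\tilde v$, we find

$$v(t,y)=W_0(y)\,t^{2i|W_0(y)|^2}+O(t^{\beta-1/4})$$

uniformly, with $W_0$ bounded and continuous. Since $v(t,x_j/t)=O(t^{\beta-1/2})$, we have $W_0(2\xi_j^+)=0$.

By Step 2 of Section 2, between two consecutive solitons $\varrho=\mathsf m(D)w+O(n+t^{-1})$, and likewise on the two outer half-lines. Here $\mathsf m$ is a unimodular multiplier whose kernel decays exponentially. Also $n=O(t^{\beta-1})$, and

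$$w(x-s)=e^{-isx/2t}w(x)+O(|s|^{1/2}X/t+s^2t^{-3/2}).$$

Hence $\varrho=\mathsf m(x/2t)w+O(t^{\beta-1})$. With the same error we may replace $\lambda$ by $\lambda^+$, and the dividing points $x_j$ by $2\xi_j^+t$. This gives (1.8) in $L^\infty$, with $W(y)=\mathsf m(y/2)W_0(y)$. The function $W$ is continuous because $W_0$ vanishes where $\mathsf m$ jumps.

Finally, $\|x\varrho\|\le Ct$. So $yW\in L^2$ by Fatou's lemma, and the $L^2$ norm of $\mathcal E$ on $|x|\ge Rt$ is at most $C/R$. Together with the uniform bound, this gives $\|\mathcal E\|\to0$. $\square$

## 5. Proof of Proposition 4.4

**Step 1 (uniqueness).** For a solution of (4.3), $\operatorname{osc}V=O(t^{1/2})$, so the right side of (3.15) is $O(t^{-1/2})$. Hence $V$ becomes arbitrarily flat as $t\to0$, and there is $A\in\mathbb C$ with

$$V(t,0)=A\,t^{2i|A|^2}+O(t^{1/2}).\tag{5.1}$$

We show that $A$ determines $V$. Let $V'$ have the same constant $A$, so that $|V-V'|\le C(t^{1/2}+|y|^{1/2}t^{3/4})$. For small $t_0$, put $h=\chi(t_0^{1/2}y)(V-V')$, where $\chi$ is a cutoff equal to one near $0$.

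Then $\|h(t_0)\|\le Ct_0^{1/4}$. For $t\ge t_0$, $h$ solves (3.17) with right side $kt^{-1}\delta\,h+e$. The commutator $e$ satisfies $\|e\|\le Ct_0^{1/2}t^{-5/4}$, so $\int_{t_0}^\tau\|e\|dt\le Ct_0^{1/4}$.

Rescale an interval $[T,\Lambda T]$, with $T$ small, to $[1,\Lambda]$. The delta potential then has strength $kT^{1/2}$. The Strichartz estimates, with the pair $L^4_tL^\infty_y$ and its dual, give

$$\|h(\cdot,0)\|_{L^4}\le C(h_*+\|e\|_{L^1L^2}).$$

So the delta term is a forcing $f_1$ of size $O(T^{1/2})(h_*+\|e\|_{L^1L^2})$. It does not contribute to $\frac d{dt}\|h\|^2$. For suitable $\Lambda$ and all small $T$, Lemma 3.16 therefore gives

$$h_*\le\Lambda^\beta\|h(T)\|+C\int_T^{\Lambda T}\|e\|dt.$$

Iterate up to a fixed small time, and use Gronwall's inequality afterwards. For fixed $t$ we get $\|h(t)\|=O(t_0^{1/4-\beta})$. Letting $t_0\to0$ shows that $V=V'$.

For $k=0$ it follows that $V=At^{2i|A|^2}$, and the proposition is clear. For $k>0$, it remains to construct, for each $|A|\le M_0+1$, one solution with the required bounds. By phase invariance only $|A|$ matters.

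**Step 2 (the Robin problem).** Let $q_0\in C_c^\infty(\mathbb R\setminus\{0\})$ be a multiple of a fixed even nonnegative function, with $\int q_0=\varphi_0\in[0,\pi/2)$. For $0\le\kappa\le1$, solve

$$iq_t+q_{xx}+2|q|^2q=\kappa\delta(x)q,\qquad q(0)=q_0.\tag{5.2}$$

The solution is global and even. On $x>0$ it belongs to $H^2$, it has $xq\in L^2$, and it solves cubic NLS with $q_x(t,0+)=\frac\kappa2q(t,0)$. This boundary problem is integrable (see [BT], [DP], [IS]). We recall how it leads to (3.20), because we need bounds uniform in $\kappa$.

Let $\psi\sim e^{izx}e_2$ and $\tilde\psi\sim e^{-izx}e_1$ be the Jost solutions at $+\infty$. Write $\psi(0)=(B,A_1)^T$, so that $\tilde\psi(0)=(A_1^*,-B^*)^T$. Put

$$\omega_\kappa(z)=\frac{z-i\kappa/4}{z+i\kappa/4}.$$

By the boundary condition, at $x=0+$ the matrix $\operatorname{diag}(1,-\omega_\kappa)$ conjugates the time equation in (1.2) at $-z$ to the one at $z$. Let $\varphi$ solve the space equation with $\varphi(0,z)=\operatorname{diag}(1,-\omega_\kappa)\tilde\psi(0,-z)$. Then $\varphi$ is analytic in $\mathbb C_+$, and $e^{-2iz^2t}\varphi$ solves both equations in (1.2). So $\varphi=a\tilde\psi+be^{4iz^2t}\psi$, where, with $A_1$ and $B$ taken at $t=0$,

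$$\begin{aligned}a&=A_1(z)A_1^*(-z)-\omega_\kappa B(z)B^*(-z),\\ b&=\omega_\kappa A_1^*(z)B^*(-z)+B^*(z)A_1^*(-z).\end{aligned}$$

For $\operatorname{Im}z\ge0$, integrating (2.4) from $+\infty$ gives $|B/A_1|\le\tan(\varphi_0/2)<1$ and $|A_1|\ge c$. Hence $|a|\ge c$ in $\overline{\mathbb C}_+$, uniformly in $\kappa$. For $x>0$, the matrix $(\varphi e^{izx}/a,\ \psi e^{-izx})$, extended to $\mathbb C_-$ by the usual symmetry, therefore solves (3.20) with $r=b/a$, and it reconstructs $q$.

The functions $A_1$ and $B$ are entire. They are bounded in horizontal strips, and $B$ decays rapidly there. So for $\kappa>0$, $r$ satisfies the hypotheses of Lemma 3.21 with $d=c\kappa$. The constants $c$ and $R$ are uniform in $\kappa$, and in $\varphi_0$ in compact subsets of $[0,\pi/2)$. Since $\omega_\kappa(0)=-1$, we have $r(0)=0$.

For $\kappa=0$, the solution $q^0$ has no solitons, and $|r(0)|=\tan\varphi_0$. By [BJM, Theorem 1.1], in our normalization,

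$$\lim_{t\to\infty}t|q^0(t,0)|^2=\frac1{4\pi}\log(1+\tan^2\varphi_0).\tag{5.3}$$

Choose $\varphi_0$ so that this limit is $|A|^2$. For $|A|\le M_0+1$, $\varphi_0$ stays in a compact subset of $[0,\pi/2)$.

**Step 3 (the limit $\kappa\to0$).** Put $\kappa=\varepsilon k$, and define $v$ and $X$ from $q$ by (1.11). At any fixed time, $q\to q^0$ in $H^1$ and $xq\to xq^0$ in $L^2$ as $\varepsilon\to0$. This follows from the $L^2$ difference estimate, conservation of energy, and the uniform smallness of the weighted tails.

We check that (3.3) holds for $q$ when $\|v\|_\infty\le M$ and $X\le t^{1/4}$. Clearly $\mathcal F\le C\varepsilon T^{3/4}$. The equation for $Jq$ has the source $2i\kappa\,tq(t,0)\delta'$. By Plancherel's theorem, the free wave generated by this source on $I$ has $L^2$ norm at most $C\kappa\|1_I\,tq(t,0)\|_{\dot H^{1/4}}$.

After parabolic rescaling to $T=1$, $q$ is bounded in $L^\infty H^1_{\rm loc}$ and $q_t$ is bounded in $L^\infty H^{-1}_{\rm loc}$. The parabolic trace theorem then bounds $q(\cdot,0)$ in $H^{1/4}$. Scaling back, the free wave has norm at most $C\varepsilon T^{3/4}$. Subtracting it from $Jq$ and applying the energy identity gives (3.3).

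Steps 1 and 2 of Section 4 now apply to $q$, and give (4.2) for $\varepsilon^2t$ small. Afterwards, Lemma 3.21 bounds $v$, since $D=ck\varepsilon t^{1/2}$. The pseudoconformal identity for (5.2) is

$$\big(X^2+4\kappa t^2|q(t,0)|^2\big)\Big|_T^{T'}=-16\mathcal N+4\kappa\int_It|q(t,0)|^2dt.$$

With Gronwall's inequality, it bounds $t^{-1/4}X$ on bounded intervals of $\varepsilon^2t$.

As in Step 3 of Section 4, a subsequence of $v(\varepsilon^{-2}t,\varepsilon y)$ converges locally uniformly to a solution of (4.3), defined for all $t>0$. By (4.2) and (5.3), its constant in (5.1) has modulus $|A|$. The bounds of Lemma 3.21 pass to the limit, with $D=ckt^{1/2}$. They hold for $y\ge0$, and hence for all $y$ by evenness. These are the bounds of Proposition 4.4. $\square$
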